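\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Characteristic alternating quotients of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be the fundamental group of a closed orientable surface of genus at least $2$. We prove that a finitely generated subgroup of infinite index in $\pi$ can be separated from any finite set of elements outside it by a surjection onto an alternating group \emph{whose kernel is characteristic}. In particular, the surface analogue of Wiegold's conjecture fails for infinitely many alternating groups in every genus.

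For punctured surfaces, we use alternating quotients to determine which groups of mapping classes consist of precisely the classes that lift to some finite regular cover. It follows that every finite index subgroup of $\SL_2(\Z)$ is the Veech group of a square-tiled surface, which completes a theorem of Ellenberg and McReynolds.
\end{abstract}

\section{Introduction}

A finite cover of a surface is often asked to do two things. It should tell some given loops apart, and it should be natural, in the sense that homeomorphisms of the surface lift to it.

Both can be had if the deck group does not matter. Scott proved that finitely generated subgroups of a surface group $\pi$ are separable \cite{Scott,Scott2}, and any finite index subgroup of $\pi$ contains a characteristic one.

The first can also be had with a simple deck group. Wilton separated finitely generated infinite index subgroups of free groups in alternating quotients \cite{Wilton}, and Buran did the same for closed surface groups \cite{Buran}. But passing to the characteristic core of their kernels replaces the alternating group by a direct power of itself.

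Simple quotients with characteristic kernel are hard to come by. Lubotzky conjectured that free groups of rank at least $3$ have none \cite{Lubotzky}. Funar and Lochak found some for closed surface groups using quantum representations \cite{FL}; these are of Lie type, and the method is developed further in \cite{DGS}. Chen, Lubotzky and Tiep found examples of Lie type for the free group of rank $2$ and asked for alternating ones \cite{CLT}, which Hanany then constructed \cite{Hanany}. We know of no alternating examples for closed surfaces in the literature. We show that there are enough of them to separate subgroups.

\begin{definition}
A subgroup $H$ of a group $G$ is \emph{characteristically $\mathcal{A}$-separable} if, whenever $\gamma_1,\ldots,\gamma_n\in G\setminus H$, some surjection $f$ from $G$ onto a finite alternating group has characteristic kernel and satisfies $f(\gamma_i)\notin f(H)$ for every $i$.
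\end{definition}

\begin{letterthm}[Main Theorem]\label{A}
Let $\pi$ be the fundamental group of a closed orientable surface of genus $g\geq 2$. Every finitely generated subgroup of infinite index in $\pi$ is characteristically $\mathcal{A}$-separable.
\end{letterthm}

Neither hypothesis can be dropped. A subgroup of index $2$ maps onto every alternating quotient of degree at least $3$, and some infinitely generated subgroups of $\pi$ are not separable at all. The degrees we obtain are arbitrarily large, but we do not determine them.

For a non-abelian finite simple group $Q$, Dunfield and Thurston showed that the mapping class group orbits of surjections $\pi\to Q$, up to automorphisms of $Q$, are classified by the image of the fundamental class in $H_2(Q;\Z)/\Out(Q)$, provided that $g$ is large compared to $Q$ \cite[Theorem 1.3]{DT}. Lubotzky asked whether this holds for all $g\geq3$, or even $g\geq 2$, as an analogue of Wiegold's conjecture \cite{Lubotzky}. The examples of \cite{FL} are of Lie type, so they say nothing about alternating $Q$.

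\begin{lettercor}\label{B}
For each $g\geq2$ this classification fails for infinitely many alternating groups $Q$.
\end{lettercor}

\begin{lettercor}\label{C}
For each $g\geq 2$ there are infinitely many $N$ such that every group containing $\pi$ as a normal subgroup surjects onto $A_N$ or $S_N$.
\end{lettercor}

Corollary \ref{C} applies, for instance, to all surface bundles of fibre genus $g$ over aspherical bases at once.

One may also ask for a cover to which only a prescribed group of mapping classes lifts. Recall that a subgroup of the extended mapping class group $\Mod^\pm(\Sigma)$ is a \emph{congruence subgroup} if it contains the kernel of the map to $\Out(\pi_1\Sigma/K)$ for some characteristic subgroup $K$ of finite index.

\begin{letterthm}\label{D}
Let $\Sigma$ be an orientable surface of finite type with at least one puncture and negative Euler characteristic. A subgroup of $\Mod^\pm(\Sigma)$ is the group of all classes that lift to some finite regular cover of $\Sigma$ if and only if it is a congruence subgroup.
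\end{letterthm}

\begin{lettercor}\label{E}
Every finite index subgroup of $\SL_2(\Z)$ is the Veech group of a square-tiled surface.
\end{lettercor}

Ellenberg and McReynolds proved this for subgroups of $\Gamma(2)$ that contain $-I$ \cite{EM}, and the general case is recorded as open in \cite{SW}. The proofs of Theorem \ref{D} and Corollary \ref{E} are short and independent of Theorem \ref{A}. Their one deep input is Asada's congruence subgroup property for $\Aut(F_2)$, needed for the corollary.

Our method comes from \cite{Wilton} and \cite{Buran}. There one starts with a compact core for $H$ and attaches a long tail. The tail makes the degree prime and makes some generator move few points, so Jordan's theorem applies. We build such a cover from \emph{two} copies of the core and cross-glue them along a slit. The result is branched over a single point. Moving that point around the surface, as in the Kodaira--Parshin construction, makes $\pi$ act on a finite set of branched covers, and the action extends to $\Aut(\pi)$. Moving it along $H$ never takes the slit out of the core, and this is what separates $H$. Since the degree is prime, a Dehn twist acts on our set as a product of two of its powers with disjoint supports. A second theorem of Jordan type, which depends on the classification of finite simple groups, then gives an alternating or symmetric action. Orientation and parity are dealt with last.

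Alternating actions on sets of epimorphisms go back to Gilman \cite{Gilman}, and our use of a redundant handle follows Gilman and \cite{DT}. Actions of this kind on which inner automorphisms are non-trivial are the basis of \cite{Hanany}. Powers of twists of prime order were combined with Jordan-type theorems by Meiri and Puder \cite{MP}.

\section{Preliminaries}

\subsection{Mapping class groups}

Until Section \ref{lifting}, $\Sigma$ is closed and oriented of genus $g\geq2$, with base point $*$. Put $\pi=\pi_1(\Sigma,*)$ and $\Sigma^\circ=\Sigma\setminus\{*\}$. Let $\Gamma^\pm$ be the extended mapping class group of $\Sigma^\circ$ and $\Gamma$ its orientation-preserving subgroup. A \emph{curve} is an essential simple closed curve, and $T_\delta$ is the Dehn twist about $\delta$. The following facts can be found in \cite[Chapters 3, 4 and 8]{FM}.
\begin{itemize}
\item $\Gamma^\pm\cong\Aut(\pi)$. Conjugation by $w\in\pi$ corresponds, up to inversion, to pushing $*$ around $w$.
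\item $\Gamma$ is generated by the twists about finitely many non-separating curves which pairwise meet at most once. All twists about non-separating curves are conjugate in $\Gamma$.
\item If $\eta$ and $\zeta$ meet once, then $T_\eta T_\zeta(\eta)=\zeta$.
\end{itemize}

\begin{lemma}\label{generate}
If $a\subset\Sigma^\circ$ is a non-separating curve, then $\Gamma$ is generated by the twists about the curves that meet $a$ exactly once.
\end{lemma}
\begin{proof}
Take generating curves as above, one of which is $a$. Let $\zeta$ be one of them which is equal to $a$ or disjoint from it. As $\zeta$ is non-separating, some curve $\eta$ meets each of $a$ and $\zeta$ once. Then $T_\zeta(\eta)$ also meets $a$ once, and $\zeta=T_\eta(T_\zeta(\eta))$. So $T_\zeta$ is the conjugate by $T_\eta$ of the twist about $T_\zeta(\eta)$.
\end{proof}

\subsection{Branched covers}

\begin{definition}[The set $X_p$]
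For a prime $p\geq7$, let $X_p$ be the set of surjections $\pi_1\Sigma^\circ\to A_p$ up to conjugation by $S_p$. Equivalently, it is the set of degree $p$ covers of $\Sigma$ which are unbranched away from $*$ and have monodromy group $A_p$.
\end{definition}

The group $\Gamma^\pm$ acts on $X_p$. The map $T_\delta^k$ changes a loop by inserting conjugates of $\delta^{\pm k}$, so
\begin{equation}\label{period}
x(\delta)^k=1\quad\Longrightarrow\quad T_\delta^k\,x=x .
\end{equation}

\subsection{Jordan's Theorem}

A transitive group of prime degree is primitive. We need two results on primitive groups with an element that moves few points.

\begin{theorem}[Jordan; {\cite[Section 3.3]{DM}}]\label{jordan}
Fix $k$. If $n$ is large enough, a primitive subgroup of $S_n$ with a non-trivial element moving at most $k$ points contains $A_n$.
\end{theorem}

\begin{theorem}[Burness--Guralnick; {\cite[Corollary 2]{BG}}]\label{BG}
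Let $G\leq\Sym(\Omega)$ be a finite primitive group. Suppose that an element of prime order $r$ fixes more than $|\Omega|/\sqrt{r+1}$ points. Then $(A_m)^s\leq G\leq S_m\wr S_s$, in the product action on $\Omega=\Delta^s$, where $\Delta$ is the set of $k$-element subsets of $\{1,\ldots,m\}$ and $1\leq k<m/2$.
\end{theorem}

\begin{lemma}\label{disjoint}
Let $G\leq\Sym(\Omega)$ be a finite primitive group. Let $t\in G$ be such that $G$ is generated by the conjugates of $t$ and the normaliser of $\langle t\rangle$. Let $p\geq7$ be a prime. Suppose that $5p$ divides the order of $t$, and that each cycle of $t$ has length $p$ or length prime to $p$. Then $G\geq\Alt(\Omega)$.
\end{lemma}
\begin{proof}
Write $t=t_1t_2$, where $t_1$ is the product of the $p$-cycles of $t$. Both factors are non-trivial powers of $t$, and their supports are disjoint. So one of them fixes at least half of $\Omega$. That one has a power of order $p$ or $5$, and Theorem \ref{BG} applies.

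Let $B=(S_m)^s$ be the base group. An element outside $B$ sends some coordinate $j$ to a coordinate $j'\neq j$. At its fixed points these two coordinates determine each other, so it fixes at most $|\Omega|/|\Delta|\leq|\Omega|/3$ points. Hence one of $t_1,t_2$ lies in $B$. It moves every point with a certain value in a certain coordinate $i$, so the other fixes all these points. For those points every coordinate except $i$ is free, so the other lies in $B$ as well.

If $t_1$ and $t_2$ were non-trivial in different coordinates, some point would be moved by both. So $t$ is non-trivial in the coordinate $i$ only. Its conjugates lie in $B$, and the normaliser of $\langle t\rangle$ preserves the coordinate $i$. Thus $G$ preserves the partition of $\Omega$ by that coordinate, and $s=1$.

Suppose that $k\geq2$. Choose $c_1,c_2\in\{1,\ldots,m\}$ with $t_1(c_1)\neq c_1$ and $t_2(c_2)\neq c_2$. Since $k\geq2$ and $m-k\geq2$, some $k$-element set contains exactly one point from each of the pairs $\{c_1,t_1(c_1)\}$ and $\{c_2,t_2(c_2)\}$. Both $t_1$ and $t_2$ move this set, a contradiction. So $k=1$.
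\end{proof}

\section{The Main Theorem and its consequences}

We prove Theorem \ref{A} in the following form.

\begin{theorem}[Main Theorem]\label{main}
Let $H<\pi$ be finitely generated of infinite index, and let $\gamma_1,\ldots,\gamma_n\in\pi\setminus H$, where $n\geq1$. There are arbitrarily large finite sets $\Omega$ with an action of $\Aut(\pi)$ such that the map $f\colon\pi\to\Sym(\Omega)$ given by inner automorphisms has image $\Alt(\Omega)$ and satisfies $f(\gamma_i)\notin f(H)$ for all $i$.
\end{theorem}

The kernel of $f$ is normalised by $\Aut(\pi)$, so it is characteristic. This gives Theorem \ref{A}.

\begin{proof}[Proof of Corollary \ref{B}]
Theorem \ref{main}, with $H$ trivial, gives infinitely many $N\geq8$ and surjections $f\colon\pi\to A_N$ whose class is fixed by the mapping class group. Such an $f$ kills no non-separating curve, since it would then kill them all.

On the other hand, both elements of $H_2(A_N;\Z)=\Z/2$ come from surjections that kill a non-separating curve. Let $\alpha=(12)(34)$ and $\alpha'=(13)(24)$, and choose $\beta$ with $\langle\alpha,\beta\rangle=A_N$. Send the standard generators of $\pi$ to $(\alpha,1,\beta,1,\ldots,1)$ or to $(\alpha,\alpha',\beta,1,\ldots,1)$. The first map factors through a free group and gives the zero class. The second gives the non-zero class, because the lifts of $\alpha$ and $\alpha'$ to the double cover of $A_N$ do not commute.
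\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Such a group maps to $\Aut(\pi)$, and its image contains the inner automorphisms. Compose with the action on $\Omega$.
\end{proof}

\section{Proof of the Main Theorem}

We fix a model for $\Sigma$. Let $S$ be a disc with $g$ holes, with outer boundary $\partial_0$ and inner boundaries $\partial_1,\ldots,\partial_g$. Let $\Sigma$ be the double of $S$, and $\iota$ the reflection that exchanges its halves. Join each $\partial_j$ to $\partial_0$ by an arc in $S$, these arcs being disjoint. Their doubles are curves $a_1,\ldots,a_g$, which cut $\Sigma$ into a sphere with $2g$ holes. Place $*$ on $\partial_1\setminus a_1$.

Folding $\Sigma$ onto $S$ gives a surjection $\rho\colon\pi\to F=\pi_1S$. The group $F$ is free on the basis $s_1,\ldots,s_g$ dual to the arcs. A Schreier graph of $F$ therefore defines a cover of $\Sigma$. It has one holed sphere and one point over $*$ for each vertex, and one lift of $a_j$ for each edge labelled $s_j$. We let $\pi$ act on the vertices on the right, through $\rho$.

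Put $a=a_g$ and $b=\partial_g$. These curves meet once. Let $R$ be a regular neighbourhood of $a\cup b$ disjoint from $\partial_1$. It is a torus with one hole.

\begin{definition}[Redundant handle]\label{redundant}
Let $\Sigma'$ be $\Sigma^\circ$ with $R$ replaced by a disc, and fix a surjection $x'\colon\pi_1\Sigma'\to A_p$. For commuting $\alpha,\beta\in A_p$, let $x_{\alpha,\beta}\in X_p$ be given by $x'$ outside $R$ and by $a\mapsto\alpha$, $b\mapsto\beta$ on $R$. Write $x_\beta=x_{1,\beta}$, and let $O$ be the $\Gamma$-orbit of $x_1$. An equivalence relation on $O$ is \emph{proper} if it has more than one class.
\end{definition}

View $\Sigma^\circ$ as $\Sigma'$ with a tube attached, whose meridian is $a$. Killing $a$ turns $\pi_1\Sigma^\circ$ into $\pi_1\Sigma'*\langle b\rangle$. Dragging one foot of the tube around a loop in $\Sigma'$ fixes the first factor and multiplies $b$, on one side, by the class of the loop. Since $x'$ is onto, for any $\mu,\nu\in A_p$ we obtain an element of $\Gamma$ which acts by
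\begin{equation}\label{slide}
x_\beta\longmapsto x_{\mu\beta\nu}\qquad\text{for all }\beta\in A_p .
\end{equation}
So all the $x_\beta$ lie in $O$. They are distinct, because $A_p$ has trivial centraliser in $S_p$.

The next lemma says that a twist cannot lose an odd prime from its period when we pass to a quotient of $O$.

\begin{lemma}\label{handle}
Let $\sim$ be a proper $\Gamma$-invariant equivalence relation on $O$. Let $\ell$ be an odd prime dividing the order of $\beta$. If $k$ is prime to $\ell$, then $T_b^k\,x_\beta\not\sim x_\beta$.
\end{lemma}
\begin{proof}
Suppose otherwise, and let $\mathcal{B}$ be the class of $x_\beta$. It is preserved by $T_b^k$, and also by $T_a$, which fixes $x_\beta$. Let $\beta$ have order $\ell^em$ with $m$ prime to $\ell$. We may replace $k$ by $km$.

The twists $T_a$ and $T_b$ act on the points $x_{\beta^i,\beta^j}$ by applying the two elementary matrices to $(i,j)$. Their $k$th powers are trivial modulo $m$ and generate $\SL_2(\Z/\ell^e)$ modulo $\ell^e$. So some word in these powers is $I$ modulo $m$ and $-I$ modulo $\ell^e$. It takes $x_\beta$ to some $x_{\beta'}\in\mathcal{B}$, and $\beta'\neq\beta$ as $\ell$ is odd.

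By \eqref{slide}, the relation that $\sim$ induces on $A_p$ is invariant under left and right multiplication. Its classes are thus the cosets of a normal subgroup, which we have just shown to be non-trivial. Hence $\mathcal{B}$ contains $x_\mu$ for every $\mu\in A_p$.

Let $\eta$ be a curve meeting $a$ once. Up to conjugacy and inversion, $x_\mu(\eta)=\nu\mu$ with $\nu$ independent of $\mu$. By \eqref{period}, $T_\eta$ fixes $x_{\nu^{-1}}$, so it preserves $\mathcal{B}$. Lemma \ref{generate} now gives $\mathcal{B}=O$, a contradiction.
\end{proof}

\begin{proposition}\label{big}
Suppose that $\Gamma^\pm$ preserves $O$. Let $\sim$ be maximal among the proper $\Gamma^\pm$-invariant equivalence relations on $O$, and let $\Omega=O/{\sim}$. Then $|\Omega|\geq p$, and the image of $\Gamma^\pm$ in $\Sym(\Omega)$ contains $\Alt(\Omega)$.
\end{proposition}
\begin{proof}
The action is primitive by maximality. Let $t$ be the image of $T_b$. By Lemma \ref{handle}, both $5$ and $p$ divide the order of $t$, so $|\Omega|\geq p$. By \eqref{period}, each cycle length of $t$ divides the order of an element of $A_p$. Such an order is either $p$ or prime to $p$. Finally, $\Gamma$ is generated by conjugates of $T_b$, and $\iota$ conjugates $T_b$ to its inverse. Apply Lemma \ref{disjoint}.
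\end{proof}

It remains to choose $x'$ so that $H$ is separated. We first move $H$ into general position with respect to the fold. The second half of the proof is a version of Baumslag's big powers argument \cite{Baumslag}.

\begin{lemma}\label{fold}
There is $\varphi\in\Aut(\pi)$ such that $\rho\varphi(H)$ contains no $\rho\varphi(\gamma_i)$, and no conjugate of a non-zero power of any $s_j$.
\end{lemma}
\begin{proof}
For this proof, move the base point slightly into $S$. Let $\mathcal{T}$ be the Bass--Serre tree of the splitting of $\pi$ along $\partial S$.

We first arrange that $H$ acts freely on $\mathcal{T}$. We may assume that $H\neq1$. By \cite{Scott,Scott2}, $H$ is the fundamental group of a compact incompressible subsurface $Z$ of a finite cover $\hat\Sigma$ of $\Sigma$. As $H$ has infinite index, $\partial Z\neq\emptyset$. Choose a pseudo-Anosov map $\psi$ of $\Sigma$ that lifts to $\hat\Sigma$. Pseudo-Anosov maps have positive translation length on the curve graph \cite{MM}. So for large $r$, the preimage of $\psi^r(\partial S)$ is at distance at least $3$ from $\partial Z$ in the curve graph of $\hat\Sigma$.

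Make both multicurves geodesic. If some $1\neq h\in H$ could be homotoped off $\psi^r(\partial S)$, its closed geodesic in $\hat\Sigma$ would cross neither of them. An embedded subloop of that geodesic would be a curve within distance $1$ of both, which is impossible. After applying an automorphism induced by $\psi^{-r}$, we may therefore assume that $H$ acts freely on $\mathcal{T}$.

Let $\tau$ be the product of the twists about the components of $\partial S$. We show that $\varphi=\tau^k$ works for large $k$. Let $v_0\in\mathcal{T}$ be the base vertex. For an oriented edge $e$, let $c_e$ be the generator of its stabiliser which $\tau$ inserts on crossing $e$. If $e_1,\ldots,e_m$ is the geodesic from $v_0$ to $wv_0$, then
\[
\tau^k(w)=c_{e_1}^k\cdots c_{e_m}^k\,w .
\]
Let $L_e$ be the axis of $\rho(c_e)$ in the Cayley tree of $F$. The map $\rho$ is injective on vertex stabilisers, and distinct edges at a vertex have stabilisers that do not commute. So for such edges $e,e'$ the lines $L_e$ and $L_{e'}$ are distinct, and their intersection is bounded.

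Put $\gamma_0=1$. Choose an $H$-invariant subtree $\mathcal{T}'$ that contains every $\gamma_iv_0$ and has finite quotient by $H$. It is locally finite, since the action is free. For its edges choose vertices $o_e\in L_e$ with $o_{he}=\rho(h)o_e$ for $h\in H$. There is a single constant $D$ which bounds
\begin{itemize}
\item the length of $L_e\cap L_{e'}$ and the distance $d(o_e,o_{e'})$, for distinct adjacent edges $e,e'$ of $\mathcal{T}'$;
\item the distance $d(\rho(\gamma_i),o_e)$, for edges $e$ of $\mathcal{T}'$ at $\gamma_iv_0$.
\end{itemize}

Let $w=h\gamma_i$ with $h\in H$ and $0\leq i\leq n$. Suppose that $m\geq1$, and put $y_j=\rho(c_{e_1}^k\cdots c_{e_j}^k)$. Join $1$ to $\rho\tau^k(w)=y_m\rho(w)$ by a path through the segments $[y_{j-1}o_{e_j},\,y_jo_{e_j}]$, for $j=1,\ldots,m$. These segments have length at least $k$, and the remaining pieces of the path have length at most $D$. Consecutive segments lie on the distinct lines $y_jL_{e_j}$ and $y_jL_{e_{j+1}}$, so they overlap in length at most $D$. Fix $k$ large compared to $D$. As we are in a tree, tightening the path leaves at least two consecutive edges of each segment. In particular $\rho\tau^k(w)\neq1$.

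If $m=0$ and $i\geq1$, then $w$ is a non-trivial element of the stabiliser of $v_0$, and $\rho\tau^k(w)=\rho(w)\neq1$. This proves the first claim.

Suppose that $\rho\tau^k(h)$ is conjugate to a non-zero power of $s_j$. The geodesic from $1$ to $\rho\tau^k(h^r)$ then runs along a single line labelled $s_j$, apart from two pieces of length independent of $r$. For $w=h^r$ the number $m$ tends to infinity with $r$. So two consecutive segments each share two consecutive edges with that line. Each segment lies on the axis of a conjugate of a boundary word of $S$, which is a single letter or a product of $g\geq2$ different letters. Hence both axes coincide with that line, contradicting the fact that they are distinct.
\end{proof}

The statement of Theorem \ref{main} is unaffected by applying an automorphism to $H$ and the $\gamma_i$. From now on we assume that $\varphi$ is the identity. Call a cycle in a Schreier graph \emph{monochromatic} if all its edges have the same label.

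\begin{lemma}\label{graft}
There are $w\in\pi$ and a connected Schreier graph $\mathcal{G}$ of $F$, with vertices $z_1$ and $z_2=z_1s_1^2$, such that the following hold.
\begin{enumerate}
\item $\mathcal{G}$ has no monochromatic cycles.
\item $H$ fixes $u_1=z_1w^{-1}$ and $u_2=z_2w^{-1}$.
\item Let $L$ be the line labelled $s_g$ through $z_1$. Every edge of $L$ separates $\mathcal{G}$. For each $i$, exactly one edge of $L$ separates $u_1\gamma_iw$ from $u_2\gamma_iw$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Schreier graph of $\rho(H)$ consists of a finite connected subgraph with trees attached. By Lemma \ref{fold} it has no monochromatic cycles, and its base vertex $u$ differs from every $u\gamma_i$.

For large $M$, the vertices $us_g^M$ and $u\gamma_is_g^M$ lie in the trees, on rays labelled $s_g$ that lead away from the finite subgraph. Choose $w$ with $\rho(w)=s_g^Ms_1s_g$, and put $z=uw$. The edge labelled $s_1$ leaving $us_g^M$ cuts off a tree. This tree contains the whole line labelled $s_g$ through $z$, but none of the vertices $u\gamma_iw$.

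Take two copies of the graph, and write $u_1,z_1$ and $u_2,z_2$ for the copies of $u,z$. Delete the edge labelled $s_1$ that leaves $z_1$, and the one that enters $z_2$, each with the tree beyond it. Join $z_1$ to $z_2$ by two edges labelled $s_1$, and attach trees at the middle vertex to obtain a Schreier graph $\mathcal{G}$.

Properties 1 and 2 are clear. The line $L$ lies in a part of $\mathcal{G}$ all of whose edges separate. A reduced path from $u_1\gamma_iw$ to $u_2\gamma_iw$ joins $L$ at $z_1s_g^{-1}$ and leaves it at $z_1$. This gives property 3.
\end{proof}

\begin{definition}[Core]
In the cover of $\Sigma$ defined by $\mathcal{G}$, let $\sigma$ be the arc from $z_1$ to $z_2$ that covers $\partial_1$ twice. Fix loops representing $w$, the $\gamma_i$ and generators of $H$. Represent each element $w^{-1}h\gamma_iw$, with $h\in H$, by concatenating them and their reverses. By property 2, the lifts of all these loops starting at $z_1$ and $z_2$ stay in one compact set.

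Choose a finite connected induced subgraph $\Theta\subset\mathcal{G}$ so large that the union $C$ of its holed spheres contains that set and $\sigma$ in its interior. We call $C$ the \emph{core}. By property 3, $L_0=L\cap\Theta$ is a path, and it contains the edge of $L$ singled out there.
\end{definition}

\begin{definition}[Tail]
Let $\Theta$ have $d$ vertices. Choose a prime $\ell>2d$ and a large prime $p\geq\ell+2d$. Take two copies $\Theta,\Theta'$ of the graph and $p-2d$ further vertices, called the \emph{tail}. For each $j$, the edges labelled $s_j$ form disjoint paths, where an isolated vertex counts as a path. Complete these to permutations $\beta_j$ as follows.
\begin{itemize}
\item $\beta_1$ is a single $p$-cycle through all its paths and the whole tail.
\item For $1<j<g$, $\beta_j$ closes each path into a cycle and fixes the tail.
\item $\beta_g$ joins $L_0$, its copy $L_0'$ and some tail vertices into one $\ell$-cycle. It closes each other path into a cycle and fixes the rest of the tail.
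\end{itemize}
Every $\beta_j$ is even, since $p$ and $\ell$ are odd and the remaining cycles come in pairs. Let $W$ be the resulting degree $p$ cover of $\Sigma$. It contains two copies $C,C'$ of the core.
\end{definition}

\begin{definition}[Slit]
Let $\xi$ be a $1$-chain modulo $2$ in the interior of the core, whose boundary consists of two points. Cut $C$ and $C'$ along $\xi$ and glue them crosswise. More formally, replace $C\sqcup C'$ by the double cover of the core, branched over $\partial\xi$, that is defined by intersection with $\xi$. Call the resulting branched cover $W(\xi)$. A path lifts to $W(\xi)$ as it does to $W$, except that it jumps between $C$ and $C'$ whenever it crosses $\xi$.
\end{definition}

\begin{lemma}\label{standard}
If $p$ is large, then $y=W(\sigma)$ has the form $x_\beta$ of Definition \ref{redundant}, with $\beta$ conjugate to $\beta_g$.
\end{lemma}
\begin{proof}
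The slit $\sigma$ covers $\partial_1$ twice. So each time a loop crosses $\partial_1$, its monodromy is changed by a product of two transpositions. Hence all monodromies are even. The handle $R$ misses $\partial_1$, so there $y$ agrees with $W$: the monodromy of $a$ is trivial and that of $b$ is $\beta_g$.

Outside $R$, a curve parallel to $\partial_1$ has a $p$-cycle as its monodromy, while $a_1$ has a product of two disjoint transpositions. The monodromy group of $\Sigma^\circ\setminus R$ is therefore primitive, and by Theorem \ref{jordan} it is $A_p$.
\end{proof}

Let $O$ be the $\Gamma$-orbit of $y$.

\begin{proposition}\label{separate}
Let $\sim$ be a proper $\Gamma$-invariant equivalence relation on $O$. For every $h\in H$ and every $i$, conjugation by $w^{-1}h\gamma_iw$ acts non-trivially on $O/{\sim}$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the chosen loop representing this element, and let $\lambda_1,\lambda_2$ be its lifts starting at $z_1,z_2$. They stay in the interior of the core. Extend the two ends of $\sigma$ simultaneously along $\lambda_1$ and $\lambda_2$. This gives a continuous family of covers, each branched over the current point of $\lambda$ only. So pushing $*$ around $\lambda$ takes $y$ to $y'=W(\xi)$, where $\xi=\sigma+\lambda_1+\lambda_2$. We must show that $y\not\sim y'$.

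The boundary of $\xi$ consists of $u_1\gamma_iw$ and $u_2\gamma_iw$. Each edge of $L_0$ corresponds to a lift of $a$ that separates the core. By Lemma \ref{graft}, exactly one of these lifts separates the two points of $\partial\xi$. So the total intersection number of $\xi$ with these lifts is odd.

The curves $b$ and $T_a(b)$ both have monodromy $\beta_g$ in $W$. Each has a lift that crosses the core along $L_0$. Modulo $2$, and away from $\partial C$, these two arcs differ by the lifts of $a$ just considered. So for one curve $\delta\in\{b,T_a(b)\}$, the arc crosses $\xi$ an odd number of times.

Consider the monodromy of $\delta$ in $y'$. A lift that enters $L_0$ now leaves from the end of $L_0'$, and vice versa. This cuts the $\ell$-cycle of $\beta_g$ into two shorter cycles. Every other cycle is a fixed tail vertex or lies in $\Theta\sqcup\Theta'$, and so has length at most $2d<\ell$. Hence the order $k$ of $y'(\delta)$ is prime to $\ell$. By \eqref{period}, $T_\delta^k\,y'=y'$.

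On the other hand, $\ell$ divides the order of $\beta_g$, so Lemma \ref{handle} gives $T_b^k\,y\not\sim y$. Since $T_a$ fixes $y$, it follows that $T_\delta^k\,y\not\sim y$. Thus $T_\delta^k$ fixes the class of $y'$ and moves the class of $y$, and the two classes differ.
\end{proof}

\section{Orientation and parity}

Two things are left. Automorphisms that reverse the orientation must act on our set, and $\pi$ must act by even permutations.

\begin{lemma}\label{mirror}
The reflection $\iota$ fixes $y$. Hence $\Gamma^\pm$ preserves $O$.
\end{lemma}
\begin{proof}
The cover $W$ is the double of a cover of $S$. So $\iota$ lifts to a reflection of $W$ which preserves $C$ and $C'$ and acts on both in the same way. This reflection fixes the preimage of $\partial S$ pointwise, and in particular it fixes $\sigma$. It therefore preserves intersection numbers with $\sigma$ modulo $2$, and it induces a lift of $\iota$ to $W(\sigma)$.
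\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{mirror} and Proposition \ref{big}, $\Aut(\pi)=\Gamma^\pm$ acts on a quotient $\Omega$ of $O$ as $\Alt(\Omega)$ or $\Sym(\Omega)$. Here $|\Omega|\geq p$, and $p$ is as large as we please. Let $f$ be the action of $\pi$ through inner automorphisms.

By Proposition \ref{separate}, $f(h\gamma_i)\neq1$ for all $h\in H$. That is, $f(\gamma_i)\notin f(H)$. In particular $f(\pi)$ is a non-trivial normal subgroup of the image of $\Aut(\pi)$, so it contains $\Alt(\Omega)$.

The sign of $f$ is a class in $H^1(\Sigma;\Z/2)$ that is invariant under $\Aut(\pi)$. The group $\mathrm{Sp}_{2g}(\Z)$ fixes no non-zero vector modulo $2$, so this class is zero. Hence $f(\pi)=\Alt(\Omega)$.
\end{proof}

\section{Prescribing the classes that lift}\label{lifting}

Now let $\Sigma$ be as in Theorem \ref{D} and put $\pi=\pi_1\Sigma$. Let $\mathcal{M}\leq\Aut(\pi)$ be the preimage of $\Mod^\pm(\Sigma)$. A mapping class lifts to the regular cover with group $U$ exactly when its representatives in $\mathcal{M}$ preserve $U$. If $K<\pi$ is characteristic of finite index, then $\mathcal{M}$ permutes the punctures of the corresponding cover.

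We will label those punctures by cycles of different lengths. Telling branch points apart by their ramification is also a step in \cite{EM}. Doing so inside an alternating quotient lets us recover the labels after taking intersections.

\begin{lemma}\label{punctures}
Let $K_0<\pi$ be characteristic of finite index $m$, and suppose that its cover $Y_0$ has at least three punctures. Let $Y$ be the cover with group $K=[K_0,K_0]K_0^m$. If $\theta\in\mathcal{M}$ fixes every puncture of $Y$, then it acts trivially on $\pi/K_0$.
\end{lemma}
\begin{proof}
Let $v\in\pi$. The deck transformations given by $v$ and $\theta(v)$ permute the punctures of $Y$ in the same way, so $q=v^{-1}\theta(v)$ fixes all of them. Take two punctures of $Y$ over different punctures of $Y_0$. Their stabilisers in $\pi$ are $K\langle c\rangle$ and $K\langle c'\rangle$, for peripheral elements $c,c'$. So $q\equiv c^i\equiv c'^{\,j}$ modulo $K$ for some $i,j$.

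Let $r,r'$ be the orders of $c,c'$ modulo $K_0$. The elements $c^r$ and $c'^{\,r'}$ go once around different punctures of $Y_0$, so they are part of a basis of $K_0/K=H_1(Y_0;\Z/m)$. In this group, $q^m$ is $im/r$ times the first and also a multiple of the second. Hence $m$ divides $im/r$. So $r$ divides $i$, and $q\in K_0$.
\end{proof}

\begin{lemma}\label{labels}
Let $Y$ be a punctured orientable surface of finite type and genus at least $2$. For all large primes $p$ there is a surjection $\pi_1Y\to A_p$ which sends the loops around the punctures to non-trivial elements of pairwise different orders.
\end{lemma}
\begin{proof}
Use the standard presentation, with relator $[a_1,b_1][a_2,b_2]\cdots c_1\cdots c_r$. Send the $c_j$ to disjoint cycles of lengths $3,5,\ldots,2r+1$, with product $\alpha$. For large $p$ there is $\beta\in A_p$ with $\beta\alpha\beta^{-1}=\alpha^2$, and then $\alpha\beta\alpha^{-1}\beta^{-1}=\alpha^{-1}$. Send $a_1$ to $\alpha$ and $b_1$ to $\beta$. Send $a_2$ to a $p$-cycle and all remaining generators to the identity. The image is primitive and contains a $3$-cycle, so it is $A_p$ by Theorem \ref{jordan}.
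\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
A normal subgroup $U$ of finite index contains a characteristic subgroup $K_0$ of finite index. Any automorphism that is inner on $\pi/K_0$ preserves $U$. So the classes that lift form a congruence subgroup.

Conversely, let $\Lambda\leq\mathcal{M}$ be the preimage of a congruence subgroup. It contains the inner automorphisms, and it contains every element of $\mathcal{M}$ that acts trivially on $\pi/K_0$, for some characteristic $K_0$ of finite index. By shrinking $K_0$ we may assume that its cover has genus at least $2$ and at least three punctures. Take $K$ and $Y$ from Lemma \ref{punctures}, and let $V\lhd K$ be the kernel of a surjection given by Lemma \ref{labels}.

An element of $\mathcal{M}$ that preserves $V$ induces an automorphism of $K/V$. It preserves orders there, so it fixes every puncture of $Y$. By Lemma \ref{punctures} it lies in $\Lambda$.

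Put $U=\bigcap_{\varphi\in\Lambda}\varphi(V)$. This is a finite intersection, and $U$ is a normal subgroup of $\pi$ preserved by $\Lambda$. The group $K/U$ is a subdirect product of copies of the simple group $A_p$. So it is a direct power of $A_p$, and the subgroups $\varphi(V)$ are exactly the maximal normal subgroups of $K$ that contain $U$.

If $\psi\in\mathcal{M}$ preserves $U$, it permutes these subgroups. So $\psi(V)=\varphi(V)$ for some $\varphi\in\Lambda$. Then $\varphi^{-1}\psi$ preserves $V$, and $\psi\in\Lambda$. Thus the stabiliser of $U$ is exactly $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Let $\Sigma$ be the once-punctured square torus, so that $\Mod^\pm(\Sigma)=\Out(F_2)=\mathrm{GL}_2(\Z)$. By Asada's theorem \cite{Asada} (see also \cite{BER}), every finite index subgroup of $\Aut(F_2)$ contains the kernel of the map to $\Aut(F_2/K)$ for some characteristic $K$ of finite index. So Theorem \ref{D} applies to every finite index subgroup of $\SL_2(\Z)$.

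The resulting cover is a square-tiled surface. By \cite{Schmithusen}, its Veech group, with the corners of the squares marked, consists of the elements of $\SL_2(\Z)$ that preserve $U$. This is the given subgroup. By Lemma \ref{labels} every corner is a cone point, so forgetting the marking does not change the Veech group.
\end{proof}

\end{document}
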